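\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\roo}{\varrho}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[On the number of equilibrium measures]
{On the number of equilibrium measures on non--conformal repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider singular value potentials of H\"older continuous matrix
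cocycles without assuming bunching, domination or irreducibility.
Using the Lipschitz norm of the matrix products as a cylinder
function, we prove that there are only finitely many ergodic
equilibrium measures. For invertible cocycles over a one--sided shift
their number is bounded in terms of the dimension, they have full
support, and they mix exponentially fast up to a period. It follows
that every transitive $C^{1+\alpha}$ repeller carries only finitely
many ergodic measures of maximal Lyapunov dimension.
\end{abstract}

\maketitle

\section{Introduction}

A H\"older potential on a transitive expanding system has exactly one
equilibrium measure, and this measure has full support and strong
mixing properties; see Bowen \cite{bo}. This is why a conformal
repeller has a unique invariant measure of full dimension. For a
non--conformal repeller the relevant potential is the singular value
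function of Falconer \cite{fa1}, \cite{fa2}, which is only
submultiplicative. K\"aenm\"aki \cite{ka} proved that every
submultiplicative cylinder function has an ergodic equilibrium
measure, and Cao, Feng and Huang \cite{cfh} extended the variational
principle to general subadditive potentials. In this work we study how
many ergodic equilibrium measures there can be.

For affine systems, where the derivative is locally constant, the
problem is well understood. K\"aenm\"aki and Vilppolainen \cite{kv}
showed that uniqueness can fail. Finiteness was proved by Feng and
K\"aenm\"aki \cite{fk} in the plane, by K\"aenm\"aki and Morris
\cite{km} in dimension three, and by Bochi and Morris \cite{bm} in
general. Bochi and Morris also showed that the measures have full
support, and Morris \cite{mo} showed that they are Bernoulli up to a
period. For nonlinear systems the known results assume either
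domination, which makes the potential essentially additive, or the
existence of holonomies, which is usually obtained from fibre
bunching, that is, from closeness to conformality. Park \cite{pa}
proved uniqueness for typical fibre--bunched cocycles, and Butler and
Park \cite{bp} treated all two--dimensional cocycles with H\"older
holonomies. To our knowledge, finiteness has remained open in general,
even for planar repellers and for fibre--bunched cocycles in dimension
three.

We prove finiteness for all H\"older cocycles. In the case
corresponding to repellers we obtain the whole of the affine picture:
a bound depending only on the dimension, full support and the
Bernoulli property, the last one with an exponential rate of mixing.

The difficulty is that without bunching the norm of a matrix product
can vary by an exponentially large factor inside one cylinder. We get
around this by applying the theorem of \cite{ka} to a different
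cylinder function, the Lipschitz norm of the product. It is
submultiplicative and has the correct energy for every invariant
measure. Hence it also has the correct pressure, and this forces the
words with large distortion to be negligible. The remaining words form
a compact family, and they can be joined to each other by using
invariant subbundles in place of the invariant subspaces of \cite{fk}
and \cite{bm}. The fact that the supremum in the variational principle
is attained is used once more to produce a spectral gap.

Let us now set up the notation and state the results precisely. Let
$I$ be a finite set and $I^*$ the set of finite words. By a
\emph{Markov chain} we mean the set $X \subset I^\N$ of sequences
$x = x_0x_1\cdots$ allowed by a $0$--$1$ matrix, and we call it
\emph{transitive} if the matrix is irreducible. We write $\sigma$ for
the left shift, $x|_n = x_0\cdots x_{n-1}$, and $[w]$ for the cylinder
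set of a word $w$. A word is \emph{admissible} if it occurs in $X$. We
fix $0<\theta<1$ and put $|x-y| = \theta^n$, where $n$ is the length
of the longest common prefix. Every H\"older map is Lipschitz if
$\theta$ is close enough to $1$. A \emph{cocycle of dimension $d$} is a
Lipschitz map $A : X \to GL_d(\R)$. We put
$A^n(x) = A(\sigma^{n-1}x)\cdots A(x)$ and
\[
  \lambda(A,\mu) = \lim_{n\to\infty} \tfrac1n \int \log\|A^n\|\,d\mu .
\]
Given cocycles $A_1,\ldots,A_r$ of dimensions $d_1,\ldots,d_r$ and
numbers $t_1,\ldots,t_r>0$, an invariant probability measure is an
\emph{equilibrium measure} if it maximises
\begin{equation} \label{eq:free}
  h_\mu + \sum_{j=1}^r t_j\lambda(A_j,\mu),
\end{equation}
where $h_\mu$ is the entropy. This class of potentials is modelled on
\cite{bm}. It includes additive H\"older potentials and the singular
value function.

In Theorem \ref{thm:main} we show that on a transitive Markov chain
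there are at most $d_1\cdots d_r$ ergodic equilibrium measures, each
fully supported and exponentially weak Bernoulli up to a period. If
the cocycles are allowed to depend also on the past, then both the
bound and the full support fail, as we see in Example
\ref{ex:twosided}. Nevertheless, we prove in Theorem
\ref{thm:twosided} that the number of ergodic equilibrium measures is
still finite, even for non--invertible matrices. The last chapter
contains the applications to repellers, iterated function systems and
hyperbolic sets.

\section{Cylinder function and tame words}

In this chapter we attach a cylinder function to the cocycles and
estimate the contribution of words with large distortion.

By a \emph{cylinder function} we mean a function
$\psi : I^* \to [0,\infty)$ with $\psi(uv) \le \psi(u)\psi(v)$. Its
\emph{pressure} and its \emph{energy} with respect to an invariant
measure $\mu$ on $I^\N$ are
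\[
  P(\psi) = \lim_{n\to\infty} \tfrac1n \log\sum_{w\in I^n}\psi(w),
  \qquad
  E_\mu(\psi) = \lim_{n\to\infty} \tfrac1n \sum_{w\in I^n}
  \mu([w])\log\psi(w).
\]
These limits, like the one defining $h_\mu$, are infima over $n$.

\begin{theorem}[{\cite[Theorems 2.6 and 4.1]{ka}}] \label{thm:vp}
  If $P(\psi)>-\infty$, then $h_\mu + E_\mu(\psi) \le P(\psi)$ for
  every invariant $\mu$, and equality holds for some ergodic $\mu$.
\end{theorem}

In \cite{ka} the function $\psi$ is assumed to be bounded below by a
geometric sequence. To get the equality in general, apply that result
to $\max\{\psi(w),\eps^{|w|}\}$ with $\log\eps < P(\psi)-\log\#I$. By
Kingman's theorem its energy for an ergodic $\mu$ is
$\max\{E_\mu(\psi),\log\eps\}$, and for a maximising measure the second
alternative is excluded by the choice of $\eps$. Recall also that
entropy and energy are integrals over the ergodic decomposition. Hence
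almost all ergodic components of an equilibrium measure are
equilibrium measures.

Until the end of Chapter 3, $X$ is a transitive Markov chain. For an
admissible word $w$ the set $X_w = \{y \in X : wy \in X\}$ is a
nonempty union of cylinders of level one. Given a cocycle $A$, we
define $A_w(y) = A^{|w|}(wy)$ for $y \in X_w$ and
\[
  b(w) = \sup_{y\in X_w}\|A_w(y)\| + \Lip(A_w).
\]
For other words we put $b(w)=0$. Norms of this kind are familiar from
Ruelle's work \cite{ru} on transfer operators with matrix weights.
Since
\[
  A_{uv}(y) = A_v(y)A_u(vy)
\]
and $y\mapsto vy$ contracts distances by the factor $\theta^{|v|}$, the
function $b$ is a cylinder function. Choose $R\ge1$ such that $b(w)$
and $\|A_w(y)^{-1}\|$ are at most $R^{|w|}$.

Let $uv$ be admissible, $|v|=k$ and $y\in X_v$. The map
$y'\mapsto A_u(vy')$ has Lipschitz constant at most $\theta^kb(u)$,
and therefore supremum norm at most $\|A_u(vy)\|+\theta^kb(u)$. As
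$\|A_u(vy)\| \le R^k\|A_{uv}(y)\|$, we get
\begin{equation} \label{eq:basic}
  b(uv) \le R^{2k}\|A_{uv}(y)\| + 2\theta^k b(u)b(v).
\end{equation}

\begin{lemma} \label{thm:energy}
  For every invariant $\mu$ on $X$ we have $E_\mu(b)=\lambda(A,\mu)$.
\end{lemma}

\begin{proof}
  We may assume that $\mu$ is ergodic. Put $\chi=E_\mu(b)$. Clearly
  $\chi\ge\lambda(A,\mu)$. Take $0<\eps<1$ and use \eqref{eq:basic}
  with $uv=x|_n$, $y=\sigma^nx$ and $k=\lfloor\eps n\rfloor$. By
  Kingman's theorem and invariance,
  $\frac1n\log(b(u)b(v))\to\chi$ in measure. Thus
  \[
    \chi \le \max\{\lambda(A,\mu)+2\eps\log R,\ \chi+\eps\log\theta\}.
  \]
  The second term is smaller than $\chi$, so the claim follows as
  $\eps\searrow0$.
\end{proof}

Let $b_j$ be the cylinder function of $A_j$, choose one $R$ for all
$j$, and put $\tau=\min_jt_j$. We define
\[
  \Psi(w) = \prod_{j=1}^r b_j(w)^{t_j}, \qquad P=P(\Psi), \qquad
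  \omega(w)=e^{-|w|P}\Psi(w).
\]
By Theorem \ref{thm:vp} and Lemma \ref{thm:energy}, $P$ is the maximum
of \eqref{eq:free}. The \emph{weight} of a set $W$ of words is
$\omega(W)=\sum_{w\in W}\omega(w)$. The numbers $z_n=\omega(I^n)$
satisfy $z_n\ge1$ and $z_n^{1/n}\to1$. We call an admissible word $w$
\emph{$K$--tame} if
\[
  b_j(w)\le K\|A_{j,w}(y)\|
  \quad\text{for all } j \text{ and all } y\in X_w .
\]

\begin{lemma} \label{thm:tame}
  Suppose $4\theta^k\le1$ and put $K=2R^{2k}$. Admissible words of
  length at most $k$ are $K$--tame. For $n>k$ the words of length $n$
  which are not $K$--tame have weight at most
  $(4\theta^k)^\tau z_kz_{n-k}$.
\end{lemma}

\begin{proof}
  The first claim follows from the choice of $R$. If $uv$ is admissible
  but not $K$--tame and $|v|=k$, then for some $j$ and $y$ the first
  term on the right--hand side of \eqref{eq:basic} is at most
  $b_j(uv)/2$. Hence $b_j(uv)\le4\theta^kb_j(u)b_j(v)$ and
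  $\omega(uv)\le(4\theta^k)^\tau\omega(u)\omega(v)$. It remains to sum
  over $u$ and $v$.
\end{proof}

\begin{remark} \label{rem:simple}
  We call an ergodic measure $\mu$ \emph{simple} if
  $\lambda(\wedge^2A_j,\mu)<2\lambda(A_j,\mu)$ for every $j$, the
  left--hand side being $-\infty$ if $d_j=1$. Let $\mu$ be any ergodic
  equilibrium measure and let $k_j$ be the multiplicity of the top
  Lyapunov exponent of $A_j$. Replacing $(A_j,t_j)$ by
  $(\wedge^{k_j}A_j,t_j/k_j)$ does not increase \eqref{eq:free} for any
  measure and does not change it for $\mu$. So the maximum stays the
  same, no new equilibrium measures appear, and $\mu$ becomes a simple
  equilibrium measure. The function $\Psi$ does not increase either,
  because $a^k+ka^{k-1}l\le(a+l)^k$ for $a,l\ge0$.
\end{remark}

\section{Irreducibility and equilibrium measure}

We first prove uniqueness and mixing under an irreducibility
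assumption, and then reduce the general case to this one.

An \emph{invariant subbundle} of $A$ is a Lipschitz map $V$ from $X$ to
a Grassmannian of $\R^d$ such that $A(x)V(x)=V(\sigma x)$. The cocycle
is \emph{irreducible} if its only invariant subbundles are $\{0\}$ and
$\R^d$. A \emph{finite extension} of $X$ is a transitive Markov chain
together with a letter--to--letter map onto $X$ which is a local
homeomorphism. We call $A$ \emph{strongly irreducible} if its pull--back
to every finite extension is irreducible.

Finite extensions arise as follows. Let $\roo(x)$ be a permutation of a
finite set $F$ depending only on $x|_k$. The skew product
$(x,i)\mapsto(\sigma x,\roo(x)i)$ is a Markov chain with letters
$(x|_k,i)$. Every path in its graph can be closed up: close it up in
the base and repeat the loop until the permutation is trivial. So the
skew product is a disjoint union of transitive chains, each of which is
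a finite extension of $X$.

\begin{lemma} \label{thm:bundle}
  If $A$ is a cocycle and $s:X\to\R^d$ is Lipschitz, then
  \[
    V(y)=\operatorname{span}\{A^n(z)s(z) : n\ge0,\ \sigma^nz=y\}
  \]
  is an invariant subbundle.
\end{lemma}

\begin{proof}
  We have $A(x)V(x)\subset V(\sigma x)$, and so
  $\dim V(x)\le\dim V(\sigma x)$. Each spanning vector is of the form
  $A_c(y)s(cy)$ for a word $c$, which is a Lipschitz function of $y$ on
  an open set. Hence the set where $\dim V$ is maximal is open, and $V$
  is locally Lipschitz there. By transitivity every point has an
  iterated preimage in this set. Therefore the set is all of $X$.
\end{proof}

In the next lemma the use of irreducible algebraic sets comes from
Bochi and Morris \cite{bm}. The first step is a topological version of
Zimmer's cocycle reduction \cite{zi}.

\begin{lemma} \label{thm:connect}
  Suppose $A_1,\ldots,A_r$ are strongly irreducible. Let
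  $s_j:X\to\R^{d_j}$ be Lipschitz maps which are all nonzero at a point
  $z_0$, let $\ell_j$ be nonzero linear functionals on $\R^{d_j}$, and
  let $y\in X$. Then there is a possibly empty word $c$ with $cy\in X$
  such that $\ell_j(A_{j,c}(y)s_j(cy))\ne0$ for every $j$.
\end{lemma}

\begin{proof}
  Let $V$ be the subbundle given by Lemma \ref{thm:bundle} for
  $A_1\otimes\cdots\otimes A_r$ and $s_1\otimes\cdots\otimes s_r$. We
  have to show that $\ell_1\otimes\cdots\otimes\ell_r$ does not vanish
  on $V(y)$.

  The group $G=\prod_jGL_{d_j}(\R)$ acts on the Grassmannian of the
  tensor product. Its orbits are semialgebraic and homogeneous, so they
  are locally closed submanifolds. The iterated preimages of any point
  are dense in $X$, and thus $V(x')$ lies in the closure of $GV(x)$ for
  all $x$ and $x'$. The orbits $GV(x)$ therefore have a common closure,
  in which each is open and dense. Hence they coincide. The orbit map
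  has smooth local sections and $X$ is totally disconnected, so there
  is a Lipschitz map $g=(g_j):X\to G$ with $V(x)=g(x)V(y)$. Writing
  $A=(A_j)$, we see that $g(\sigma x)^{-1}A(x)g(x)$ belongs to the
  stabiliser $H$ of $V(y)$.

  The group $H$ preserves the real algebraic set
  \[
    Z=\{(\xi_1,\ldots,\xi_r) : \xi_1\otimes\cdots\otimes\xi_r\in V(y)\}
  \]
  and permutes its irreducible components $Z_1,\ldots,Z_q$. The
  stabiliser of a component is closed and of finite index, hence open.
  So the permutation $\roo(x)$ induced by $g(\sigma x)^{-1}A(x)g(x)$ is
  locally constant. The point $(g_j(z_0)^{-1}s_j(z_0))_j$ lies in $Z$,
  say in $Z_1$. Let $W_j(i)$ be the span of the projection of $Z_i$ to
  $\R^{d_j}$. Then $W_j(1)\ne\{0\}$ and
  \[
    A_j(x)g_j(x)W_j(i)=g_j(\sigma x)W_j(\roo(x)i).
  \]
  On the transitive component of the skew product which contains
  $(y,1)$, the map $(x,i)\mapsto g_j(x)W_j(i)$ is thus a nonzero
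  invariant subbundle. Strong irreducibility gives $W_j(1)=\R^{d_j}$.
  So none of the polynomials $\ell_j(\xi_j)$ vanishes identically on
  $Z_1$. Since $Z_1$ is irreducible, neither does their product.
\end{proof}

\begin{proposition} \label{thm:join}
  Suppose $A_1,\ldots,A_r$ are strongly irreducible. For every $K$
  there are $L\in\N$ and $\delta>0$ such that for any $K$--tame words
  $u$ and $v$ we can find a word $c$ with $|c|\le L$ and
  $\omega(ucv)\ge\delta\omega(u)\omega(v)$.
\end{proposition}

\begin{proof}
  Consider all data $(s_j),(\ell_j),z_0,y$ as in Lemma
  \ref{thm:connect} with $|s_j|\le1$, $\Lip(s_j)\le1$,
  $|s_j(z_0)|\ge1/K$ and $\|\ell_j\|=1$. By the Arzel\`a--Ascoli
  theorem they form a compact set in the uniform topology. For each
  word $c$ the function
  \[
    F_c=\min_j|\ell_j(A_{j,c}(y)s_j(cy))|,
  \]
  taken to be zero if $cy\notin X$, is continuous on this set. By Lemma
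  \ref{thm:connect} and compactness there are $L$ and $\eta>0$ such
  that $\max_{|c|\le L}F_c\ge\eta$ everywhere.

  Take $z_0\in X_u$ and unit vectors $e_j$ with
  $|A_{j,u}(z_0)e_j|=\|A_{j,u}(z_0)\|$. Put $s_j=A_{j,u}e_j/b_j(u)$ on
  $X_u$ and $s_j=0$ elsewhere. Take also $y'\in X_v$, put $y=vy'$, and
  choose unit functionals $\ell_j$ such that
  $|A_{j,v}(y')\xi|\ge\|A_{j,v}(y')\|\,|\ell_j(\xi)|$ for all $\xi$.
  These data belong to our compact set. If $F_c\ge\eta$, then
  $cy\in X_u$ and
  \[
    b_j(ucv)\ge|A_{j,v}(y')A_{j,c}(y)A_{j,u}(cy)e_j|
    \ge\eta K^{-1}b_j(u)b_j(v)
  \]
  for every $j$. This proves the claim.
\end{proof}

We now work with a family of good words whose complement has small
weight, in the spirit of Climenhaga and Thompson \cite{ct}.

\begin{proposition} \label{thm:bounded}
  If $A_1,\ldots,A_r$ are strongly irreducible, then
  $C_0=\sup_nz_n<\infty$.
\end{proposition}

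\begin{proof}
  Since $z_k^{1/k}\to1$, we can fix $k$ with
  $(4\theta^k)^\tau z_k\le\frac12$. Let $L$ and $\delta$ correspond to
  $K=2R^{2k}$, and put $M_n=\max_{i\le n}z_i$. Suppose $M_n>M_k$ and
  $M_n=z_i$, where $k<i\le n$. By Lemma \ref{thm:tame} the $K$--tame
  words of length $i$ have weight at least $M_n/2$. Joining pairs of
  them by Proposition \ref{thm:join} gives distinct words of length
  between $2i$ and $2i+L$. Hence
  \[
    \kappa M_{2n+L}\ge(\kappa M_n)^2,\qquad \kappa=\delta/(4L+4).
  \]
  If $(M_n)$ is unbounded, choose $n$ with $M_n>M_k$ and
  $\kappa M_n\ge2$. Iteration gives $\kappa M_{2^l(n+L)}\ge2^{2^l}$ for
  all $l$, which contradicts $z_n^{1/n}\to1$.
\end{proof}

Let us call a set $W$ of words \emph{thick} if
\[
  \liminf_{n\to\infty}\tfrac1n\,\omega(\{w\in W:|w|\le n\})>0 .
\]
We say that $\UU$ \emph{overlaps} $\VV$ if there are arbitrarily long
words which are both a suffix of a word in $\UU$ and a prefix of a word
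in $\VV$.

\begin{theorem} \label{thm:unique}
  If $A_1,\ldots,A_r$ are strongly irreducible, then the equilibrium
  measure is unique and has full support.
\end{theorem}

\begin{proof}
  We first show that if $\UU$ and $\VV$ are thick sets of $K$--tame
  words, then $\UU$ overlaps $\VV$. Join each pair $u\in\UU$, $v\in\VV$
  with $|u|,|v|\le n$ by Proposition \ref{thm:join}. Counted with
  multiplicity, the resulting words have weight at least a constant
  times $n^2$. Counted without multiplicity, they have weight at most
  $C_0(2n+L)$. So the multiplicity is unbounded as $n\to\infty$. A
  decomposition of a given word as $ucv$ is determined by $|u|$ and
  $|c|\le L$. Hence there are coincidences $ucv=u'c'v'$ with
  $|u'|-|uc|$ arbitrarily large, and this gives the overlap.

  Next we use an estimate from Bowen's uniqueness argument \cite{bo2}.
  Let $\mu$ be an equilibrium measure and suppose that the cylinders of
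  $W\subset I^n$ have total measure $a\ge\frac12$. Since entropy and
  energy are infima, Jensen's inequality gives
  \[
    0\le\sum_{w\in I^n}\mu([w])\log\frac{\omega(w)}{\mu([w])}
    \le a\log\omega(W)+(1-a)\log C_0+\log2 .
  \]
  Thus $\omega(W)\ge1/(4C_0)$. By Lemma \ref{thm:tame} and Proposition
  \ref{thm:bounded}, we can fix $K$ so that for every $n$ the words of
  length $n$ which are not $K$--tame have weight at most $1/(8C_0)$.
  Consequently, if a set of words has measure at least $\frac12$ on
  each level, then its $K$--tame members form a thick set.

  Suppose $\mu_1$ and $\mu_2$ are distinct ergodic equilibrium measures.
  Choose a word $e$ and a number $\alpha$ with
  $\mu_1([e])>\alpha>\mu_2([e])$. Let $\UU$ consist of the $K$--tame
  words in which every suffix of length at least $N$ contains $e$ with
  frequency greater than $\alpha$. Let $\VV$ consist of the $K$--tame
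  words in which every prefix of length at least $N$ contains $e$ with
  frequency less than $\alpha$. By Birkhoff's theorem, applied in both
  time directions in the natural extensions, these sets are thick when
  $N$ is large. But $\UU$ does not overlap $\VV$. This contradiction
  proves the uniqueness.

  Finally, let $\mu$ be the equilibrium measure and $e$ an admissible
  word. The set $\VV$ of $K$--tame words of positive measure is thick.
  Extend each $u\in\VV$ to an admissible word $uce$ with $|c|\le\#I$.
  Since the matrices are invertible, this changes $b_j$ and
  $\|A_{j,u}(y)\|$ by bounded factors only. So the extended words form a
  thick set $\UU$ of $K'$--tame words for some $K'\ge K$. As $\UU$
  overlaps $\VV$, the word $e$ occurs in a word of positive measure.
  Hence $\mu([e])>0$.
\end{proof}

We say that $\mu$ is \emph{exponentially weak Bernoulli up to a period}
if $\mu=\frac1p\sum_{i=0}^{p-1}\nu\circ\sigma^{-i}$, where $\nu$ is a
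$\sigma^p$--invariant probability measure such that, for some $C$ and
$\rho<1$ and all $k,n\ge1$,
\begin{equation} \label{eq:wb}
  \sum_{w\in I^{pk}}\sup_{S\text{ Borel}}
  \bigl|\nu([w]\cap\sigma^{-p(k+n)}S)-\nu([w])\nu(S)\bigr|\le C\rho^n .
\end{equation}
Then the natural extension of $(\sigma^p,\nu)$ is Bernoulli by
\cite{fo}. Approximation by locally constant functions also shows that
H\"older functions have exponentially decaying correlations for
$(\sigma^p,\nu)$.

The following proof uses the projective transfer operator of Guivarc'h
and Le Page \cite{gl}; see Park and Piraino \cite{pp} for the typical
fibre--bunched case. Here the required contraction comes from Theorem
\ref{thm:vp}. From now on $C$ denotes a constant which may change from
line to line.

\begin{theorem} \label{thm:mixing}
  If $A_1,\ldots,A_r$ are strongly irreducible, then the equilibrium
  measure $\mu$ is exponentially weak Bernoulli up to a period.
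\end{theorem}

\begin{proof}
  We pass to exterior powers as in Remark \ref{rem:simple} and keep the
  old notation. Irreducibility may be lost, but $\mu$ is now simple, it
  is still the only equilibrium measure, and $1\le z_n\le C_0$.

  Let $Y$ be the product of $X$ and the projective spaces of the
  $\R^{d_j}$. We write its points as $\zeta=(y,\xi_1,\ldots,\xi_r)$,
  where the $\xi_j$ are unit row vectors defined up to sign. Put
  $\roo_j(\zeta,\zeta')=\max\{|y-y'|,|\xi_j\wedge\xi_j'|\}$ and use the
  metric $\roo=\max_j\roo_j$. For $y\in X_w$ we write
  $\eta_j=\xi_jA_{j,w}(y)$ and
  \[
    F_w\zeta=\bigl(wy,(\eta_j/|\eta_j|)_j\bigr),\qquad
    g_w(\zeta)=e^{-|w|P}\prod_j|\eta_j|^{t_j}.
  \]
  Let $\LL_wf=g_w\cdot f\circ F_w$, extended by zero where
  $y\notin X_w$, and let $\LL=\sum_{a\in I}\LL_a$. Then
  $\LL^n=\sum_{w\in I^n}\LL_w$.

  Let $D_j(w)$ be the smallest number which is at least
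  $\theta^{|w|}b_j(w)^2$ and satisfies
  $|\eta_j\wedge\eta_j'|\le D_j(w)\roo_j(\zeta,\zeta')$ whenever
  $y,y'\in X_w$. Then
  \begin{equation} \label{eq:contr}
    |\eta_j||\eta_j'|\,\roo_j(F_w\zeta,F_w\zeta')
    \le D_j(w)\roo_j(\zeta,\zeta').
  \end{equation}
  Together with $F_{uv}=F_u\circ F_v$, this shows that $D_j$ is a
  cylinder function. With a suitable choice of signs,
  $|\eta_j-\eta_j'|\le3b_j(w)\roo_j(\zeta,\zeta')$, and so
  $D_j\le3b_j^2$. Writing $A_{j,u}(vy')$ as $A_{j,u}(vy)$ plus an error
  of norm at most $\theta^{|v|}b_j(u)|y-y'|$, we also get
  \[
    D_j(uv)\le3b_j(v)^2\sup_y\|\wedge^2A_{j,u}(y)\|
    +\theta^{|v|}b_j(u)^2b_j(v)^2 .
  \]
  Take $uv=x|_{2n}$ with $|u|=|v|=n$ and write
  $\lambda_j=\lambda(A_j,\mu)$. Kingman's theorem and Lemma
  \ref{thm:energy}, applied also to $\wedge^2A_j$, give
  \begin{equation} \label{eq:gap}
    2E_\mu(D_j)\le2\lambda_j+
    \max\{\lambda(\wedge^2A_j,\mu),\,2\lambda_j+\log\theta\}<4\lambda_j.
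  \end{equation}

  Put $\eps=\min\{1,\tau/2\}$. The function
  $\Phi_j=D_j^\eps b_j^{t_j-2\eps}\prod_{i\ne j}b_i^{t_i}$, taken to be
  zero on inadmissible words, is a cylinder function and
  $\Phi_j\le3\Psi$. If $P(\Phi_j)\ge P$, then the measure given by
  Theorem \ref{thm:vp} for $\Phi_j$ is an equilibrium measure for
  $\Psi$, and hence equal to $\mu$. But $E_\mu(\Phi_j)<E_\mu(\Psi)$ by
  \eqref{eq:gap}. We conclude that $P(\Phi_j)<P$.

  For $y,y'\in X_w$ we have
  $|g_w(\zeta)-g_w(\zeta')|\le C\omega(w)\roo(\zeta,\zeta')^\eps$.
  Bounding a minimum by the geometric mean and using \eqref{eq:contr},
  we also have
  \[
    \min\{g_w(\zeta),g_w(\zeta')\}\,\roo_j(F_w\zeta,F_w\zeta')^\eps
    \le e^{-|w|P}\Phi_j(w)\roo(\zeta,\zeta')^\eps .
  \]
  If only one of $y,y'$ lies in $X_w$, then $\roo(\zeta,\zeta')=1$.
  Therefore the norm $\|\cdot\|_\eps$ of the space of $\eps$--H\"older
  functions on $Y$ satisfies
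  \begin{equation} \label{eq:ly}
    \|\LL_wf\|_\eps\le e^{-|w|P}\sum_j\Phi_j(w)\|f\|_\eps
    +C\omega(w)\|f\|_\infty .
  \end{equation}
  Summing over $w$, we get
  $\|\LL^nf\|_\eps\le C\rho^n\|f\|_\eps+C\|f\|_\infty$ for some
  $\rho<1$. Moreover $\|\LL^nf\|_\infty\le C_0\|f\|_\infty$. By the
  theorem of Ionescu Tulcea and Marinescu \cite{itm}, after increasing
  $\rho<1$,
  \[
    \LL^n=\sum_{\gamma\in\Gamma}\gamma^n\Pi_\gamma+O(\rho^n)
  \]
  on the H\"older space, where $\Gamma$ is a finite subset of the unit
  circle and the $\Pi_\gamma$ are bounded projections.

  Let $m_0$ be the product of the rotation invariant probability
  measures on the projective spaces and of a counting measure on $X$
  having one atom in each cylinder of level one. By Lemma
  \ref{thm:tame} there is $K$ for which the $K$--tame words of each
  length have weight at least $\frac12$. Hence
  $\inf_nm_0(\LL^n1)>0$. Let $f_0$ be the limit of
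  $\frac1n\sum_{i<n}\LL^i1$ and let $m$ be a weak accumulation point of
  $\frac1n\sum_{i<n}(\LL^*)^im_0$. Then $\LL f_0=f_0\ge0$, $\LL^*m=m$
  and $m(f_0)=m_0(f_0)>0$. Normalise so that $m(f_0)=1$. The projection
  $\mu'$ of $f_0m$ to $X$ is invariant and
  \[
    \mu'([w]\cap\sigma^{-|w|-n}S)=\int1_S\,\LL^n\LL_wf_0\,dm .
  \]
  In particular $\mu'([w])\le C\omega(w)$. This gives
  $h_{\mu'}+E_{\mu'}(\Psi)\ge P$, and so $\mu'=\mu$. Since
  $\|\LL_wf_0\|_\eps\le C\omega(w)$ by \eqref{eq:ly}, we obtain
  \begin{equation} \label{eq:expansion}
    \mu([w]\cap\sigma^{-|w|-n}S)
    =\sum_{\gamma\in\Gamma}\gamma^nc_\gamma(w,S)+O(\rho^n\omega(w))
  \end{equation}
  uniformly in $w$ and $S$.

  By the mean ergodic theorem, the numbers $\gamma$ for which
  $c_\gamma$ is not identically zero are exactly the eigenvalues of
  $f\mapsto f\circ\sigma$ on $L^2(\mu)$. As $\mu$ is ergodic, they form
  a group, which is then the group of $p$th roots of unity for some
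  $p$. Let $S_0$ be an atom of the $\sigma$--algebra of
  $\sigma^p$--invariant sets and put $\nu=\mu(\,\cdot\mid S_0)$. Then
  $\mu=\frac1p\sum_{i<p}\nu\circ\sigma^{-i}$. Apply
  \eqref{eq:expansion} to $S\cap S_0$ with $|w|$ and $n$ divisible by
  $p$. The main term does not depend on $n$, and since $\nu$ is ergodic
  for $\sigma^p$, it equals $\mu(S_0)\nu([w])\nu(S)$. Summing over $w$
  proves \eqref{eq:wb}.
\end{proof}

We can now remove the irreducibility assumption.

\begin{theorem} \label{thm:main}
  Let $X$ be a transitive Markov chain, let
  $A_j:X\to GL_{d_j}(\R)$ be H\"older continuous and let $t_j>0$ for
  $j=1,\ldots,r$. Then there are at most $d_1\cdots d_r$ ergodic
  equilibrium measures. Each of them has full support and is
  exponentially weak Bernoulli up to a period.
\end{theorem}

\begin{proof}
  Choose a finite extension $\tilde X$ and, for each $j$, a strictly
  increasing chain of invariant subbundles
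  $\{0\}=V_{j,0}\subset\cdots\subset V_{j,n_j}=\R^{d_j}$ over
  $\tilde X$, in such a way that $\sum_jn_j$ is as large as possible.
  Since $\tilde X$ is totally disconnected, there are Lipschitz frames
  adapted to these chains. In these frames $A_j$ is block triangular,
  with diagonal blocks $A_j^{(1)},\ldots,A_j^{(n_j)}$. The blocks are
  strongly irreducible, for otherwise one of the chains could be
  refined on a further extension.

  For every ergodic $\nu$ on $\tilde X$ we have
  $\lambda(A_j,\nu)=\max_i\lambda(A_j^{(i)},\nu)$. Indeed, one
  inequality is clear. For the other, a constant diagonal conjugation
  makes the off--diagonal blocks arbitrarily small, and
  $\lambda(\,\cdot\,,\nu)$ is upper semicontinuous.

  The map $\tilde X\to X$ is boundedly finite--to--one and so preserves
  entropy. Hence every ergodic equilibrium measure $\mu$ on $X$ lifts to
  an ergodic equilibrium measure $\nu$ on $\tilde X$. Choose $i_j$ with
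  $\lambda(A_j,\nu)=\lambda(A_j^{(i_j)},\nu)$. Then $\nu$ is an
  equilibrium measure of $A_1^{(i_1)},\ldots,A_r^{(i_r)}$, and by
  Theorem \ref{thm:unique} it is determined by $(i_1,\ldots,i_r)$. This
  leaves at most $n_1\cdots n_r\le d_1\cdots d_r$ possibilities. Full
  support and \eqref{eq:wb} pass to letter--to--letter factors, so the
  remaining claims follow from Theorems \ref{thm:unique} and
  \ref{thm:mixing}.
\end{proof}

\begin{remark}
  The bound cannot be improved. Take the full shift on
  $I=\prod_j\{1,\ldots,d_j\}$ and let $A_j(x)$ be diagonal, with the
  entry $2$ in the place given by the $j$th coordinate of $x_0$ and
  with the other diagonal entries equal to $1$. Each choice of one
  diagonal place for every $j$ gives a different Bernoulli equilibrium
  measure.
\end{remark}

\section{Two--sided cocycles}

We now let the matrices depend on the whole of $x\in I^\Z$. A
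fibre--bunched cocycle is conjugated to a one--sided H\"older cocycle
by its stable holonomies, so Theorem \ref{thm:main} applies to it. In
general the theorem fails. The following example uses the exchange of
expanding and contracting directions known from Bochi \cite{bc} and
Bocker--Neto and Viana \cite{bv}.

\begin{example} \label{ex:twosided}
  Let $\#I=N\ge2$, $a>N$ and $D=\operatorname{diag}(a,a^{-1})$. Put
  $A(x)=D$ if $x_0=x_1$. Otherwise let $n,m\le\infty$ be the lengths of
  the maximal constant blocks of $x$ ending at $0$ and beginning at
  $1$, and put $A(x)=OD$, where $O$ is the rotation taking the
  direction of $(1,a^{-n})$ to that of $(a^{-m},1)$. Then
  $A:I^\Z\to SL_2(\R)$ is H\"older. Since $D^n(a^{-n},1)=(1,a^{-n})$,
  the product over a block takes the unit vector in the direction
  $(a^{-n},1)$ to the corresponding unit vector of the next block. By
  Oseledets' theorem, $\lambda(A,\mu)=0$ for every ergodic $\mu$ not
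  supported on a fixed point. As $h_\mu\le\log N<\log a$, the ergodic
  measures maximising $h_\mu+\lambda(A,\mu)$ are exactly the $N$ Dirac
  measures at the fixed points.
\end{example}

In the rest of this chapter $A_1,\ldots,A_r$ are H\"older maps from
$I^\Z$ to square matrices, not necessarily invertible, and
\eqref{eq:free} is not identically $-\infty$. This includes cocycles
over two--sided Markov chains: extend the entries to H\"older functions
on $I^\Z$ and multiply by zero whenever $x_0x_1$ is not allowed. We
identify invariant measures on $I^\Z$ and on $I^\N$.

We begin by replacing a cocycle with a locally constant family of
operators. They act on objects which are functions of the future and
distributions in the past, as in Blank, Keller and Liverani
\cite{bkl}.

\begin{lemma} \label{thm:linear}
  Let $A$ be a H\"older map from $I^\Z$ to $d\times d$ matrices. There
  are bounded operators $T_w$ on a Banach space $\BB$ with
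  $T_{uv}=T_vT_u$, a cylinder function $b$, and $\beta<1$, with the
  following properties.
  \begin{itemize}
    \item[(1)] $\|A^{|w|}(x)\|\le\|T_w\|\le b(w)$ for $x\in[w]$.
    \item[(2)] Let $x\in[w]$ and $w=w_1w_2w_3$ with all $|w_i|\ge n$,
    and put $M=A^{|w_2|}(\sigma^{|w_1|}x)$. There are operators
    $S_1:\BB\to\R^d$ and $S_3:\R^d\to\BB$ with $\|S_i\|\le Cb(w_i)$ and
    \[
      \|T_w-S_3MS_1\|\le C\beta^nb(w_1)b(w_2)b(w_3).
    \]
    \item[(3)] $E_\mu(b)=\lambda(A,\mu)$ for every ergodic $\mu$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Write $x=p.y$, where $p$ is the past and $y$ the future. Choose
  $\beta<1$ such that $A$ varies by at most $C\beta^{2k}$ on points
  agreeing in the coordinates $-k,\ldots,k-1$. We use the metrics with
  parameter $\beta$ on pasts and futures, and the norm $\sup+\Lip$ on
  all Lipschitz spaces. The norm of a matrix function $F(p,y)$ will be
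  the Lipschitz norm of $y\mapsto F(\,\cdot\,,y)$, as a map into the
  Lipschitz functions of $p$. This norm is submultiplicative. It is
  finite for $A$, since
  $\min\{\beta^{2k},\beta^{2l}\}\le\beta^{k+l}$. Let $b(w)$ be the norm
  of $A_w(p,y)=A^{|w|}(p.wy)$. As $A_{uv}(p,y)=A_v(pu,y)A_u(p,vy)$,
  this is a cylinder function.

  Let $\mathcal G$ be the space of Lipschitz functions of $p$ with
  values in the row vectors, and let $\BB$ be the space of Lipschitz
  maps $y\mapsto U_y\in\mathcal G^*$. Define
  \[
    (T_wU)_y(g)=U_{wy}\bigl(p\mapsto g(pw)A_w(p,y)\bigr).
  \]
  Then $T_{uv}=T_vT_u$ and $\|T_w\|\le b(w)$. Testing with
  $U_y(g)=g(p)\xi$ and constant $g$ gives the lower bound in (1).

  For (2), let $x=p_0.wy_0$ and substitute
  \begin{equation} \label{eq:three}
    A_w(p,y)=A_{w_3}(pw_1w_2,y)\,A_{w_2}(pw_1,w_3y)\,A_{w_1}(p,w_2w_3y)
  \end{equation}
  into the definition of $T_w$. Replace $p$ by $p_0$ in $g(pw)$,
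  $A_{w_3}$ and $A_{w_2}$, and replace $y$ by $y_0$ in $U_{wy}$,
  $A_{w_1}$ and $A_{w_2}$. In each case the variable is attached to a
  word of length at least $n$. So each replacement changes the factor
  concerned by at most $2\beta^n$ times $\|g\|$, $\|U\|$ or $b(w_i)$,
  respectively. The resulting operator is $S_3MS_1$, where
  \[
    S_1U=U_{wy_0}\bigl(A_{w_1}(\,\cdot\,,w_2w_3y_0)\bigr),\qquad
    (S_3\xi)_y(g)=g(p_0w)A_{w_3}(p_0w_1w_2,y)\xi ,
  \]
  the functional being applied to each row. This proves (2).

  The same replacements in \eqref{eq:three} give
  $b(w)\le Cb(w_1)b(w_3)(\|M\|+\beta^nb(w_2))$. Take $|w_i|=n$. By
  Kingman's theorem, $\chi=E_\mu(b)$ satisfies
  $3\chi\le2\chi+\max\{\lambda(A,\mu),\chi+\log\beta\}$. Hence
  $\chi\le\lambda(A,\mu)$, and the converse follows from (1).
\end{proof}

Let $T_{j,w}$ and $b_j$ correspond to $A_j$, and let
$T_w=\bigotimes_jT_{j,w}$ act on the projective tensor product of the
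spaces, which we denote again by $\BB$. Then
$\|T_w\|=\prod_j\|T_{j,w}\|$. From now on
\[
  \Psi(w)=\prod_j\|T_{j,w}\|^{t_j},
\]
and $P$, $\omega$ and thickness refer to this function. By Theorem
\ref{thm:vp} and Lemma \ref{thm:linear}, $P$ is the maximum of
\eqref{eq:free} and is also the pressure of $\prod_jb_j^{t_j}$. Put
$t=\max_jt_j$. Since each factor of $\Psi$ is submultiplicative,
\begin{equation} \label{eq:loss}
  \frac{\omega(w_1\cdots w_m)}{\omega(w_1)\cdots\omega(w_m)}
  \ge\biggl(\frac{\|T_{w_1\cdots w_m}\|}
  {\|T_{w_1}\|\cdots\|T_{w_m}\|}\biggr)^{t}
\end{equation}
whenever the denominators are nonzero. We write
$\hat T_w=T_w/\|T_w\|$. For unit elements $v\in\BB$ and
$\phi\in\BB^*$, let $v\otimes\phi$ be the operator
$\xi\mapsto\phi(\xi)v$, and let $N_\eps(v,\phi)$ be the set of words
for which $\hat T_w$ is within $\eps$ of $\pm v\otimes\phi$. For
$G\subset I^\Z$ we put $W_n(G)=\{x|_n:x\in G\cap\sigma^{-n}G\}$.

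\begin{lemma} \label{thm:anchor}
  Let $\mu$ be a simple ergodic equilibrium measure. There are unit
  elements $v_\mu\in\BB$ and $\phi_\mu\in\BB^*$ with
  $\phi_\mu(v_\mu)\ne0$ such that for every $\eps>0$ some set $G$ of
  positive measure satisfies $W_n(G)\subset N_\eps(v_\mu,\phi_\mu)$ for
  all large $n$.
\end{lemma}

\begin{proof}
  We argue as in Raghunathan's proof \cite{ra} of Oseledets' theorem.
  Let $(f_n)$ be a subadditive sequence with $f_1$ bounded above, and
  let $\chi>\chi'>\lim\frac1n\int f_n\,d\mu$. Birkhoff's theorem and the
  averaging inequality of \cite[Lemma 2.2]{ka}, applied to
  $\max\{f_n,\chi'n\}$, show that for almost every $x$
  \begin{equation} \label{eq:uniform}
    f_k(\sigma^ix)\le\chi k+o(n)\quad\text{uniformly in }|i|,k\le n .
  \end{equation}

  For each $w$ with $T_w\ne0$, choose unit elements $v_w$ and $\phi_w$
  which minimise $\delta(w)=\|\hat T_w-v_w\otimes\phi_w\|$ up to an
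  error $e^{-|w|}$. Consider the words $w_n^+=x_0\cdots x_{n-1}$ and
  $w_n^-=x_{-n}\cdots x_{-1}$. For almost every $x$ we have
  $\|T_{w_n^\pm}\|=e^{\lambda n+o(n)}$, where
  $\lambda=\sum_j\lambda(A_j,\mu)$ is finite. Cut these words into three
  almost equal parts and use Lemma \ref{thm:linear}(2) for each $j$. The
  matrix $M$ is within $\|\wedge^2M\|^{1/2}$ of a matrix of rank at most
  one. Apply \eqref{eq:uniform} to $\log b_j(x|_n)$ and
  $\log\|\wedge^2A_j^n(x)\|$. Since $\mu$ is simple, it follows that
  $\delta(w_n^\pm)\to0$ exponentially fast.

  As $\hat T_{w_{n+1}^+}=e^{o(n)}T_{x_n}\hat T_{w_n^+}$, the operator
  $v_{w_{n+1}^+}\otimes\phi_{w_{n+1}^+}$ is exponentially close to one
  of the form $\xi\otimes\phi_{w_n^+}$. Hence $\phi_{w_{n+1}^+}$ is
  exponentially close to $\pm\phi_{w_n^+}$, and $\phi_{w_n^+}$ converges
  up to sign, exponentially fast, to a limit $\phi(x)$. In the same way
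  $v_{w_n^-}$ converges up to sign to a limit $v(x)$. If
  $\phi(x)(v(x))=0$, then $\hat T_{w_n^+}\hat T_{w_n^-}$ is
  exponentially small. This can happen only on a null set, because
  $\frac1{2n}\log\|T_{w_n^-w_n^+}\|\to\lambda$ in measure.

  The map $x\mapsto(\pm v(x),\pm\phi(x))$ is measurable and separably
  valued. We can therefore choose $(\pm v_\mu,\pm\phi_\mu)$ in the
  support of its distribution with $\phi_\mu(v_\mu)\ne0$. By Egorov's
  theorem there is a set $G$ of positive measure on which both
  convergences are uniform and both limits are, up to sign, within
  $\eps/4$ of the chosen elements. If $w=x|_n$ with $x,\sigma^nx\in G$
  and $n$ is large, then $\delta(w)$ is small, $\phi_w$ is close to
  $\pm\phi(x)$, and $v_w$ is close to $\pm v(\sigma^nx)$. Here we have
  also taken $G$ so that $\delta(w_n^+)\to0$ uniformly on it. This
  proves the claim.
\end{proof}

\begin{lemma} \label{thm:upper}
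  If $a=|\phi(v)|>0$ and $\eps\le a^2/8$, then
  $\omega(N_\eps(v,\phi)\cap I^n)\le(2/a)^t$ for every $n$.
\end{lemma}

\begin{proof}
  Let $S$ be within $\eps$ of $\pm v\otimes\phi$. If
  $|\phi(\xi)|\ge\frac a4\|\xi\|$, then
  $|\phi(S\xi)|\ge\frac a2|\phi(\xi)|$ and $\|S\xi\|\le2|\phi(\xi)|$.
  So this cone is invariant. It contains $v$, and therefore a product of
  $m$ such operators has norm at least $a(a/2)^m$. If $z$ is the weight
  in question, \eqref{eq:loss} gives
  $\omega(I^{nm})\ge a^t((a/2)^tz)^m$. The left--hand side grows
  subexponentially in $m$, and the claim follows.
\end{proof}

The next lemma takes the place of Bowen's estimate. We use Kingman's
decomposition theorem \cite{ki}: if $(f_n)$ is an integrable
subadditive sequence and $\lim\frac1n\int f_n\,d\mu$ is finite, then
there is an integrable function, with this limit as its integral, whose
Birkhoff sums are bounded above by $f_n$ almost everywhere. We denote
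Birkhoff sums by $\Sigma_n$.

\begin{lemma} \label{thm:thick}
  Let $\mu$ be an ergodic equilibrium measure and $\mu(G)>0$. If
  $C_1=\sup_n\omega(W_n(G))$ is finite, then $\bigcup_nW_n(G)$ is thick.
\end{lemma}

\begin{proof}
  Choose $\psi$ with $\int\psi\,d\mu=E_\mu(\Psi)$ and
  $\Sigma_n\psi(x)\le\log\Psi(x|_n)$. Let
  $J(x)=-\log\mu(x_0\mid x_{-1},x_{-2},\ldots)$. Then
  $\int J\,d\mu=h_\mu$, and $e^{-\Sigma_nJ(x)}$ is the conditional
  probability of $x|_n$ given the past. Hence
  $\int_{[w]}e^{\Sigma_nJ}d\mu\le1$ for $w\in I^n$. The function
  $f=\psi+J-P$ has integral zero, and on
  $G_n=G\cap\sigma^{-n}G$ we have
  \begin{equation} \label{eq:exp}
    \int_{G_n}e^{\Sigma_nf}d\mu\le\omega(W_n(G))\le C_1 .
  \end{equation}

  Fix $n$. Let $\kappa$ be the first return time to $G$ under
  $\sigma^n$, and put $F=\Sigma_{n\kappa}f$ on $G$. By Kac's formula,
  $\int_G\kappa\,d\mu\le1$ and $\int_GF\,d\mu=\int_{G'}\Sigma_nf\,d\mu$,
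  where $G'=\bigcup_k\sigma^{nk}G$. Since $G'$ is $\sigma^n$--invariant,
  the last integral equals $\frac1k\int_{G'}\Sigma_{nk}f\,d\mu$ for
  every $k$, and so it vanishes by the ergodic theorem. On the other
  hand, $F^+\le2\log\kappa+\kappa^{-2}e^F$, and \eqref{eq:exp} gives
  \[
    \int_GF^-d\mu=\int_GF^+d\mu\le2+C_1\sum_{k=1}^\infty k^{-2}=:C_2 .
  \]
  On $G_n$ we have $F=\Sigma_nf$. If $\mu(G_n)>0$, then Jensen's
  inequality in \eqref{eq:exp} yields
  $\omega(W_n(G))\ge\mu(G_n)e^{-C_2/\mu(G_n)}$. By ergodicity,
  $\mu(G_n)\ge\mu(G)^2/2$ for a set of $n$ of positive lower density.
  This finishes the proof.
\end{proof}

We fix a pair $(v_\mu,\phi_\mu)$ for each simple ergodic equilibrium
measure, and write $\mu\to\nu$ if $\phi_\nu(T_cv_\mu)\ne0$ for some
possibly empty word $c$.

\begin{proposition} \label{thm:nocycle}
  There is no cycle $\mu_1\to\mu_2\to\cdots\to\mu_q\to\mu_1$ of $q\ge2$
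  distinct simple ergodic equilibrium measures.
\end{proposition}

\begin{proof}
  Suppose there is one, with pairs $(v_i,\phi_i)$ and connecting words
  $c_1,\ldots,c_q$. The operator
  \[
    T_{c_q}(v_q\otimes\phi_q)\cdots T_{c_1}(v_1\otimes\phi_1)
  \]
  is a nonzero multiple of $v\otimes\phi_1$, where
  $v=T_{c_q}v_q/\|T_{c_q}v_q\|$, and $a=|\phi_1(v)|>0$. Take a small
  $\eps>0$, and let $G_1,\ldots,G_q$ be the sets given by Lemma
  \ref{thm:anchor}, the inclusions being valid for $n\ge n_0$. Put
  $\UU_i=\bigcup_{n\ge n_0}W_n(G_i)$. Choose a word having different
  measures under $\mu_1$ and $\mu_2$. By shrinking $G_1$ and $G_2$, we
  may assume that its frequencies converge uniformly on these sets in
  both time directions. Then $\UU_1$ does not overlap $\UU_2$. By Lemmas
  \ref{thm:upper} and \ref{thm:thick}, each $\UU_i$ is thick.

  Fix $w_i\in\UU_i$ for $i\ge3$ and consider the words
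  $w=w_1c_1w_2c_2\cdots w_qc_q$ with $w_1\in\UU_1$ and $w_2\in\UU_2$. If
  $\eps$ is small enough, they all belong to $N_{a^2/8}(v,\phi_1)$, and
  by \eqref{eq:loss} they satisfy
  $\omega(w)\ge\delta\omega(w_1)\omega(w_2)$ with a constant $\delta>0$.
  Restrict to $|w_1|,|w_2|\le n$. Counted with multiplicity, these words
  have weight at least a constant times $n^2$. Counted without
  multiplicity, they have weight $O(n)$ by Lemma \ref{thm:upper}. So the
  multiplicity is unbounded. As in the proof of Theorem
  \ref{thm:unique}, $\UU_1$ then overlaps $\UU_2$, which is a
  contradiction.
\end{proof}

The absence of cycles produces a chain of invariant subspaces. We bound
its length by a compactness argument of the kind used by Ringrose
\cite{ri}.

\begin{theorem} \label{thm:twosided}
  Let $A_1,\ldots,A_r$ be H\"older maps from a two--sided Markov chain
  to square matrices and let $t_j>0$. If \eqref{eq:free} is not
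  identically $-\infty$, then there are only finitely many ergodic
  equilibrium measures.
\end{theorem}

\begin{proof}
  As in Remark \ref{rem:simple}, each ergodic equilibrium measure is a
  simple equilibrium measure for one of finitely many tuples of exterior
  powers. So it suffices to bound the number of simple ones.

  Put $s=\frac12\min_jt_j$ and
  $\Psi_0(w)=\prod_j\|T_{j,w}\|^{t_j-s}$, so that
  $\Psi(w)=\|T_w\|^s\Psi_0(w)$. Let $\Delta(w)$ be the distance from
  $T_w$ to the operators of finite rank. By Lemma \ref{thm:linear},
  for some $\beta<1$,
  \[
    \sum_{w\in I^{3n}}\Delta(w)^s\Psi_0(w)
    \le C\beta^{sn}\biggl(\sum_{w\in I^n}\prod_jb_j(w)^{t_j}\biggr)^3
    =\beta^{sn}e^{3nP+o(n)}.
  \]
  We can therefore fix a length $l$ and, for $w\in I^l$, numbers
  $\eps_w>0$ and finite rank operators $Q_w$ with
  $\|T_w-Q_w\|\le\eps_w$ and
  \begin{equation} \label{eq:essential}
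    \sum_{w\in I^l}(3\eps_w)^s\Psi_0(w)<e^{lP}.
  \end{equation}

  Let $\mu_1,\ldots,\mu_N$ be distinct simple ergodic equilibrium
  measures, with pairs $(v_k,\phi_k)$. By Proposition \ref{thm:nocycle}
  we can number them so that $\mu_i\to\mu_k$ never holds for $i<k$. Let
  $V_k$ be the closed span of all $T_cv_i$ with $i\le k$, and let
  $V_0=\{0\}$. These subspaces are invariant, and $\phi_k$ vanishes on
  $V_{k-1}$. The norm $\|T_w\|_k$ of the operator induced on
  $V_k/V_{k-1}$ is a cylinder function, and
  \[
    |\phi_k(T_wv_k)|\le\|T_w\|_k\le\|T_w\| .
  \]
  For $w\in N_\eps(v_k,\phi_k)$ the left--hand side is at least
  $(\phi_k(v_k)^2-\eps)\|T_w\|$. Lemma \ref{thm:anchor}, Poincar\'e
  recurrence and Kingman's theorem thus show that $\|T_w\|_k$ and
  $\|T_w\|$ have the same energy for $\mu_k$. Hence the cylinder
  function $\|T_w\|_k^s\Psi_0(w)$ has pressure at least $P$. Since
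  pressure is an infimum,
  \[
    \sum_{w\in I^l}\|T_w\|_k^s\Psi_0(w)\ge e^{lP}.
  \]
  By \eqref{eq:essential}, for every $k$ there is $w\in I^l$ with
  $\|T_w\|_k>3\eps_w$.

  Fix $w\in I^l$. For each $k$ with $\|T_w\|_k>3\eps_w$, choose
  $\xi_k\in V_k$ with $\|\xi_k\|\le1$ and
  $\operatorname{dist}(T_w\xi_k,V_{k-1})>3\eps_w$. The vectors
  $T_w\xi_k$ are $3\eps_w$--separated, so the vectors $Q_w\xi_k$ are
  $\eps_w$--separated. They lie in a fixed bounded subset of a finite
  dimensional space, and so their number is bounded in terms of $w$
  alone. Summing over $w\in I^l$ gives a bound for $N$.
\end{proof}

\section{Measures of maximal Lyapunov dimension}

Let $\alpha_1\ge\cdots\ge\alpha_d$ be the singular values of
$B\in GL_d(\R)$. For $0\le s<d$ and $k=\lfloor s\rfloor$ the singular
value function is
\begin{equation} \label{eq:svf}
  \fii^s(B)=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k}
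  =\|\wedge^kB\|^{k+1-s}\|\wedge^{k+1}B\|^{s-k},
\end{equation}
and for $s\ge d$ it is $|\det B|^{s/d}$. We put
\[
  N(d,s)=
  \begin{cases}
    \binom dk\binom d{k+1}, & k<s<k+1\le d,\\
    \binom ds, & s\in\{0,\ldots,d-1\},\\
    1, & s\ge d.
  \end{cases}
\]

Let $f$ be a $C^{1+\alpha}$ map of a $d$--dimensional Riemannian
manifold. A \emph{repeller} is a compact locally maximal set
$\Lambda=f(\Lambda)$ on which $\|(D_xf^n)^{-1}\|$ tends to zero
uniformly. We assume that $f$ is transitive on $\Lambda$. An
\emph{$s$--equilibrium measure} is an invariant measure on $\Lambda$
which maximises
\begin{equation} \label{eq:rep}
  h_\mu(f)+\lim_{n\to\infty}\tfrac1n
  \int\log\fii^s\bigl((D_xf^n)^{-1}\bigr)\,d\mu(x).
\end{equation}
The \emph{Lyapunov dimension} of an ergodic measure is the unique $s$
for which \eqref{eq:rep} vanishes. The \emph{singularity dimension}
$s(\Lambda')$ of a nonempty compact invariant set
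$\Lambda'\subset\Lambda$ is the supremum of the Lyapunov dimensions of
the ergodic measures on it. Equivalently, it is the zero of the
pressure on $\Lambda'$.

\begin{theorem} \label{thm:repeller}
  Let $\Lambda$ be a transitive $C^{1+\alpha}$ repeller.
  \begin{itemize}
    \item[(1)] For every $s\ge0$ there are at most $N(d,s)$ ergodic
    $s$--equilibrium measures. Each has support $\Lambda$ and is the
    image under a Markov coding of a measure which is exponentially weak
    Bernoulli up to a period.
    \item[(2)] The number of ergodic measures of maximal Lyapunov
    dimension is at least one and at most $N(d,s(\Lambda))$.
    \item[(3)] Every nonempty compact invariant set
    $\Lambda'\subsetneq\Lambda$ satisfies $s(\Lambda')<s(\Lambda)$.
  \end{itemize}
\end{theorem}

\begin{proof}
  A Markov partition gives a transitive Markov chain $X$ and a boundedly
  finite--to--one H\"older factor map $\pi:X\to\Lambda$. This map
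  preserves entropy, and every ergodic measure has an ergodic lift. The
  pull--back of the tangent bundle to $X$ has a H\"older orthonormal
  frame. Let $A(x)$ be the transpose of $(D_{\pi x}f)^{-1}$ in this
  frame. Then $A^n(x)$ is the transpose of $(D_{\pi x}f^n)^{-1}$, and
  (1) follows from \eqref{eq:svf} and Theorem \ref{thm:main}, factors
  with exponent zero being omitted.

  Restrict $\Psi$ to the words occurring in $\pi^{-1}\Lambda'$ and apply
  Theorem \ref{thm:vp} with $s=s(\Lambda')$. This shows that the
  supremum defining $s(\Lambda')$ is attained. An ergodic measure of
  Lyapunov dimension $s(\Lambda)$ is an $s(\Lambda)$--equilibrium
  measure, so (2) follows from (1). Such a measure has support
  $\Lambda$, which gives (3).
\end{proof}

By Feng and Simon \cite{fs}, the Hausdorff dimension of an ergodic
measure on $\Lambda$ is at most its Lyapunov dimension. Hence, whenever
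$\dim_H\Lambda=s(\Lambda)$, there are at most $N(d,s(\Lambda))$ ergodic
measures of full Hausdorff dimension, and they have the properties in
(1). For recent results establishing this equality on surfaces, see Li,
Pan, Tong and Xu \cite{lptx}.

The same proof applies to an iterated function system $(f_i)_{i\in I}$
of contracting $C^{1+\alpha}$ diffeomorphisms with coding map $\pi$, by
taking $A(x)$ to be the transpose of $D_{\pi\sigma x}f_{x_0}$. No
separation condition is needed. In particular, removing one map from
such a system strictly decreases its singularity dimension, which for
affine maps is a theorem of Bochi and Morris \cite{bm}. Finally, by a
two--sided Markov coding, Theorem \ref{thm:twosided} shows that on any
hyperbolic basic set of a $C^{1+\alpha}$ diffeomorphism the singular
value potentials of the derivative, and of its restrictions to the
stable and unstable bundles, have only finitely many ergodic
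equilibrium measures.

\end{document}
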